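\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth Quasi-Periodic Operators With Thin Spectrum]{Smooth Quasi-Periodic Continuum Schr\"odinger Operators With Zero-Dimensional Cantor Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct smooth quasi-periodic potentials on the real line for which the spectrum of the Schr\"odinger operator is a Cantor set of zero Lebesgue measure, and in fact of zero Hausdorff dimension. They exist for every number $d\ge3$ of frequencies and a dense $G_\delta$ set of frequency vectors. The potentials can be taken arbitrarily small and real-analytic in the space variable, with Fourier coefficients that decay at any prescribed subexponential rate. The spectrum is purely singular continuous for every phase. This answers a question of Damanik, Fillman, and Lukic, within a class in which Damanik, Fillman, and Gorodetski had doubted that examples exist. The main step shows that a slowly modulated finite-gap potential can be corrected to an exact finite-gap potential by a perturbation that is small on a fixed complex neighborhood of the torus.
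\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Quasi-periodic Schr\"odinger operators
$$
H_{\omega,V,\theta}=-\frac{d^2}{dx^2}+V(\theta+x\omega),\qquad \theta\in\T^d=\R^d/2\pi\Z^d,\quad \omega\in\R^d,
$$
have been a central subject of spectral theory for fifty years. A recurring theme is that smoothness of $V$ forces the spectrum to be thick, because the potential is a weak perturbation at high energies. For analytic $V$ and Diophantine $\omega$, Dinaburg and Sinai \cite{DS} found absolutely continuous spectrum, and Eliasson \cite{E} showed that the spectrum is purely absolutely continuous at high energies. When $d=2$, the relevant perturbation theory needs no arithmetic condition. Conjugacies to rotations at arbitrary irrational frequency were obtained by Avila, Fayad, and Krikorian \cite{AFK} and Hou and You \cite{HY} in the analytic category, and by Argentieri and Fayad \cite{AF} in the smooth category.

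A lattice operator has no high-energy region, and there the critical almost Mathieu operator has spectrum of zero measure \cite{AK,L}, and of zero Hausdorff dimension for some frequencies \cite{LS}. In the continuum, zero-measure Cantor spectrum was first obtained by Damanik, Fillman, and Gorodetski \cite{DFG} for potentials generated by subshifts; see also \cite{LSS}. In their introduction they express doubt that a smooth quasi-periodic potential can have this property. Damanik, Fillman, and Lukic \cite{DFL} then adapted a construction of Avila \cite{A} to produce continuous limit-periodic examples, including ones with zero-dimensional spectrum. They asked whether there are quasi-periodic examples.

Our purpose is to show that smooth quasi-periodic examples exist as soon as $d\ge3$. The main result is Theorem~\ref{t.main}. Given any function $\gamma(t)=o(t)$ and a topologically generic $\omega\in\R^d$, it provides a function $V$ for which $\sum_k|\hat V(k)|e^{\gamma(|k|)}$ is as small as we please and the entire spectrum of $H_{\omega,V,\theta}$ has Hausdorff dimension zero. Thus no Fourier decay condition weaker than analyticity guarantees spectrum of positive measure, or even of positive dimension, regardless of how weak the potential is. The potentials are real-analytic in $x$. We do not decide whether $V$ itself can be real-analytic on $\T^d$.

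The potential is a limit of finite-gap potentials with varying frequencies, in the spirit of the Anosov-Katok method \cite{AnK}. At each stage we move $\omega$ into a rational hyperplane $\ell^\perp$ and fix a tiny $\delta$. We open gaps at spacing just above $2\delta$, add $\delta\cos(\ell\cdot\theta)$ to the potential, and push $\omega$ slightly off the hyperplane. The new term varies slowly along orbits and sweeps most energies through a gap. Transfer matrices then become large, and this makes the bands short, as in \cite{A,DFL}. Three frequencies are needed so that the available gap labels remain dense after one resonance has been imposed. The gain from a third frequency has a precedent in Fayad's mixing reparametrizations of linear flows \cite{F}. Exponentially small spectral intervals for slow modulations of a periodic potential were analyzed in depth by Fedotov and Klopp \cite{FK}.

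The difficulty is to repeat this step. The short bands move with the phase $\theta$, and the union over phases may contain intervals. We remove the phase dependence exactly, by correcting the modulated potential to a finite-gap potential on the same torus. The correction tends to zero on a fixed complex neighborhood of the torus, although the number of gaps tends to infinity. To find it, we glue together exactly solvable systems defined over different parts of the complex energy plane. The matrix part of the gluing follows the use of local models in Riemann-Hilbert analysis \cite{DZ}. We combine it with a conformal welding of the energy plane, which matches the Floquet exponents of the pieces.

\bigskip

Section~\ref{sec:fg} describes the finite-gap potentials that we use, and Section~\ref{sec:glue} contains the gluing procedure. We apply it in Section~\ref{sec:def} to change the frequency and open gaps, and in Section~\ref{sec:adi} to slow modulations. In Section~\ref{sec:thin} we estimate the resulting spectra and prove the main theorem.

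\section{Finite-Gap Pairs and Their Floquet Theory}\label{sec:fg}

In this section we describe the class of potentials within which the construction takes place. They are finite-gap potentials in the classical sense \cite{DMN}. We define them by their Floquet solutions, since this is the structure that has to be preserved. The vector $\omega\in\R^d$ is arbitrary and may be rational.

A \emph{body} is a nonempty bounded open convex set $K=-K\subset\R^d$. We put $\T_K=\{\theta\in\C^d/2\pi\Z^d:\im\theta\in K\}$, and write $K'\Subset K$ if $K'$ is a body whose closure lies in $K$. A holomorphic map is \emph{real} if it commutes with complex conjugation.

A \emph{system} over an open set $U\subset\C$ is a holomorphic map $A:U\times\T_K\to\mathfrak{sl}(2,\C)$. It stands for the equations $Y'=A(z,\theta+x\omega)Y$. The eigenvalue equation for $H_{\omega,V,\theta}$ corresponds to
$$
A_V(z,\theta)=\begin{pmatrix}0&1\\V(\theta)-z&0\end{pmatrix}.
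$$
A \emph{gauge} is a holomorphic map $B:U\times\T_K\to\mathrm{PGL}(2,\C)$. We represent it locally by matrices of determinant one, which are unique up to sign. Gauges act on systems by
$$
B*C=BCB^{-1}+(\partial_\omega B)B^{-1},\qquad \partial_\omega=\omega\cdot\nabla_\theta,
$$
and $B$ maps solutions of $C$ to solutions of $B*C$. For $k\in\Z^d$ and a traceless matrix $X$ with $X^2=-I$, independent of $\theta$, we have the gauge
$$
e_k(X)=\exp\big(\tfrac12(k\cdot\theta)X\big),\qquad e_k(X)*(\kappa X)=\big(\kappa+\tfrac12k\cdot\omega\big)X.
$$

Let $\sigma_-=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. A gauge is \emph{regular at infinity} if it is holomorphic at $z=\infty$ and $B(\infty,\theta)\in I+\C\sigma_-$. A system is of \emph{Schr\"odinger type} if $A+z\sigma_-$ is holomorphic at $z=\infty$ and its value there has upper right entry $1$. The gauges that are regular at infinity form a group which preserves the systems of Schr\"odinger type. Indeed, conjugation by $I+c\sigma_-$ preserves $\sigma_-$ and all upper right entries, and a commutator with $\sigma_-$ has upper right entry zero.

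\begin{defi}\label{d.floquet}
Let $A$ be a real system over $U$. A Floquet structure for $A$ consists of a gauge $B(z,\theta)$ and holomorphic functions $X(z)\in\mathfrak{sl}(2,\C)$, $\kappa(z)\in\C$, defined for $z\in U\cap\C_+$, such that
$$
A=B*(\kappa X),\qquad X^2=-I,\qquad B(z,0)=I,
$$
and such that every $E\in U\cap\R$ has a label. Here $k\in\Z^d$ is a label of $E$ if $Be_k(X)$ extends to a real gauge over a disc centered at $E$.
\end{defi}

A triple with $B(z,0)\ne I$ is understood to stand for
$$
\big(B(z,\theta)B(z,0)^{-1},\ B(z,0)X(z)B(z,0)^{-1},\ \kappa(z)\big).
$$
With this convention, a real gauge $S$ carries a Floquet structure $(B,X,\kappa)$ for $A$ to a Floquet structure $(SB,X,\kappa)$ for $S*A$ with the same labels. Floquet structures are also preserved by real conformal changes of $z$ that respect the upper half-plane.

\begin{defi}
Let $V$ be real and holomorphic on $\T_K$. We call $(\omega,V)$ a finite-gap pair on $K$ if $A_V$ has a Floquet structure over $\C$ for which $B$ extends to a real gauge near $z=\infty$ that is regular at infinity.
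\end{defi}

For example, $(\omega,0)$ is a finite-gap pair on every body, with $B=I$ and $\kappa=\sqrt z$.

We will use the following observation. Suppose that $V$ is real and that $A_V(z,\cdot)=B*C$ for some $z\in\C$ and a constant matrix $C$. Then, for every $\theta\in\T^d$,
\begin{equation}\label{e.crit}
z\in\sigma(H_{\omega,V,\theta})\iff\det C\in[0,\infty).
\end{equation}
Indeed, there is a nonzero bounded solution if $\det C\ge0$, and an exponential dichotomy otherwise.

\begin{prop}\label{p.structure}
For a finite-gap pair $(\omega,V)$, the spectrum of $H_{\omega,V,\theta}$ is independent of $\theta\in\T^d$ and has the form
$$
\Sigma(\omega,V)=[E_0,\infty)\setminus\bigcup_{j=1}^m(E_j^-,E_j^+),\qquad E_0<E_1^-<E_1^+<\dots<E_m^+ .
$$
Put $I_0=(-\infty,E_0]$, $I_j=[E_j^-,E_j^+]$, $\Omega=\C\setminus\bigcup_{j=0}^mI_j$, and $\Omega_j=\Omega\cup I_j$. After replacing $(X,\kappa)$ by $(-X,-\kappa)$ if necessary, the following statements hold.
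\begin{itemize}
\item[{\rm (a)}] $B$, $X$, and $\kappa$ extend to real holomorphic maps over $\Omega$. We have $\im\kappa>0$ on $\C_+$ and $\kappa'>0$ on $\Omega\cap\R$.
\item[{\rm (b)}] There are $k_0=0$ and $k_1,\dots,k_m\in\Z^d$ such that
\begin{equation}\label{e.charts}
B_j=Be_{k_j}(X),\qquad C_j=\kappa_jX,\qquad\text{where }\kappa_j=\kappa-\tfrac12k_j\cdot\omega,
\end{equation}
extend holomorphically over $\Omega_j$, and $A_V=B_j*C_j$. The function $\det C_j$ is negative in the interior of $I_j$ and vanishes exactly at the endpoints of $I_j$.
\item[{\rm (c)}] $C_0$ is of Schr\"odinger type, and $\det C_0=z+O(1)$ at infinity.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{e.crit}, $\kappa$ is never real on $\C_+$, so we may assume $\im\kappa>0$ there. Let $E\in\R$ have label $k$, and let $\tilde B$ be the extension of $Be_k(X)$. Then $C=\tilde B^{-1}*A_V$ is a real holomorphic extension of $(\kappa-\frac12k\cdot\omega)X$. In particular, \eqref{e.crit} applies near $E$, the spectrum is independent of $\theta$, and $D=\det C$ takes values in $[0,\infty)$ only at real points. There are four cases.

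If $D(E)>0$, then $\kappa-\frac12k\cdot\omega=\pm\sqrt D$ has a real holomorphic extension near $E$, and hence so do $X$ and $B$. Since $\im\kappa>0$ on $\C_+$, we get $\kappa'(E)>0$.

If $C(E)=0$, then $D$ vanishes at $E$ to some order $p\ge2$. The set $\{D>0\}$ contains $p$ arcs issuing from $E$, all of which must be real. Thus $p=2$ and $D''(E)>0$. So $\sqrt D$ is real and holomorphic with a simple zero, $C/\sqrt D$ is holomorphic, and we reach the same conclusions. In both cases $E$ is an interior point of the spectrum.

If $D(E)=0$ and $C(E)\ne0$, we claim that $D'(E)\neq0$, so that $E$ separates an interval of spectrum from a gap. With $F=\tilde B^{-1}\partial_z\tilde B$, differentiation of $A_V=\tilde B*C$ gives $-\tilde B^{-1}\sigma_-\tilde B=C'+[F,C]+\partial_\omega F$. Multiply by $C$, take the trace, and average over $\T^d$. This shows that $D'(E)$ is the mean of the entry $Y_{12}$ of $Y=\tilde BC\tilde B^{-1}$. The matrices $Y(\theta)$ are real, nonzero, and nilpotent. By continuity they lie in one half of the nilpotent cone, so $Y_{12}$ does not change sign. If $Y_{12}\equiv0$, then $Y_{11}\equiv0$, and $\partial_\omega Y=[A_V,Y]$ yields $Y_{21}\equiv0$, which is absurd. The claim follows.

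If $D(E)<0$, then $E$ lies in a gap and $X(E+i0)$ is a purely imaginary matrix. For another label $k'$, the map $e_{k-k'}(X(E+i0))$ would be real, and differentiating at $\theta=0$ gives $k=k'$.

Near infinity we may take $k=0$, and then $C$ is of Schr\"odinger type. This gives (c), and the form of the spectrum follows by compactness. A label of $E$ is also a label of all nearby points, so each $I_j$ has a single label $k_j$, and $k_0=0$. The local extensions patch together to give (a) and \eqref{e.charts}. Finally, $\kappa$ increases strictly on each band and has the same value at the two ends of each bounded gap. Hence $\kappa_j$ has no zeros in $\Omega$.
\end{proof}

\begin{lemma}\label{l.stable}
Let $(\omega,V)$ be a finite-gap pair and let $M,\tau>0$. Suppose that $V':\T^d\to\R$ is continuous and $|\omega'-\omega|+\|V'-V\|_\infty$ is sufficiently small. Then, for every $\theta$, each $E\in\sigma(H_{\omega',V',\theta})\cap(-\infty,M]$ lies within $\tau$ of $\Sigma(\omega,V)$, and the Lyapunov exponent of $(\omega',V')$ at $E$ is at most $\tau$.
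\end{lemma}

\begin{proof}
Fix $E_*\in\R\cap\Omega_j$. For $(E,\omega',V')$ near $(E_*,\omega,V)$, the substitution $Y=B_j(E_*,\theta+x\omega')Z$ turns the eigenvalue equation into a uniformly small perturbation of $Z'=C_j(E_*)Z$. If $E_*\notin\Sigma(\omega,V)$, the exponential dichotomy persists. Otherwise $C_j(E_*)$ has imaginary eigenvalues, and a small perturbation has growth rate at most $\tau$. We conclude by compactness of $[-\|V\|_\infty-1,M]$.
\end{proof}

\section{Gluing Systems Over the Energy Plane}\label{sec:glue}

In this section we assemble a Schr\"odinger operator from systems that are given over different regions of the $z$-plane. The body $K$ and a finite index set $\mathcal J$ are fixed. All other data depend on an integer $n\to\infty$, which we suppress.

We are given a bounded sequence of frequency vectors $\omega$ and closed discs $\Delta_j$, $j\in\mathcal J$, with real centers, which converge to pairwise disjoint closed discs. Near each circle $\Gamma_j=\partial\Delta_j$ we are given a real holomorphic function $\psi_j$ and a real gauge $S_j$. The neighborhoods may shrink with $n$. We assume:
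\begin{itemize}
\item[(G1)] $\psi_j(z)-z$ and $S_j-I$ tend to zero together with their first $z$-derivatives, uniformly for $z\in\Gamma_j$ and locally uniformly for $\theta\in\T_K$.
\end{itemize}
Let $\Delta_\infty$ be the closed unbounded region bounded by the curves $\psi_j(\Gamma_j)$. For each $j\in\mathcal J\cup\{\infty\}$ we are given a real system $A_j$ over a neighborhood of $\Delta_j$, and we assume:
\begin{itemize}
\item[(G2)] $A_\infty\circ\psi_j=S_j*A_j$ near $\Gamma_j$.
\item[(G3)] $A_\infty$ is of Schr\"odinger type, and $A_\infty(z_*,\cdot)\to A_W(z_*,\cdot)$ locally uniformly on $\T_K$, for a fixed function $W$ and a fixed $z_*$ outside the limiting discs.
\end{itemize}

\begin{prop}\label{p.glue}
Let $K'\Subset K$. For large $n$ there is a real holomorphic function $\tilde V$ on $\T_{K'}$, and for each $j\in\mathcal J\cup\{\infty\}$ there are a real conformal map $f_j$ and a real gauge $R_j$ over a neighborhood of $\Delta_j$, with the following properties.
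\begin{itemize}
\item[{\rm (i)}] The sets $f_j(\Delta_j)$ cover $\C$ and have disjoint interiors, and the $f_j$ respect the upper half-plane. Near $\Gamma_j$ we have $f_j=f_\infty\circ\psi_j$ and $R_j=(R_\infty\circ\psi_j)S_j$. Moreover, $f_\infty(z)=z+O(1/z)$ and $R_\infty$ is regular at infinity.
\item[{\rm (ii)}] $A_{\tilde V}\circ f_j=R_j*A_j$.
\item[{\rm (iii)}] $f_j(z)-z$, $R_j-I$, and $\tilde V-W$ tend to zero uniformly on $\Delta_j\times\T_{K'}$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $K'\Subset K''\Subset K$ and let $\theta$ range over $\T_{K''}$. For $z\in\Delta_j$, $j \in \mathcal J$, let $z^\circ$ be its radial projection to $\Gamma_j$. Let $\chi$ be a smooth radial cutoff of fixed profile, equal to $0$ near the center and to $1$ near $\Gamma_j$. Define
$$
\Psi_j(z)=z+\chi(z)\big(\psi_j(z^\circ)-z^\circ\big),\qquad \hat S_j(z,\theta)=\exp\big(\chi(z)\log S_j(z^\circ,\theta)\big).
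$$
By (G1), both are $C^1$-close to the identity as functions of $z$. In particular, $\Psi_j$ is a diffeomorphism of $\Delta_j$ onto the closed interior of $\psi_j(\Gamma_j)$. On $\Psi_j(\Delta_j)$, let $\mu$ be the Beltrami coefficient of $\Psi_j^{-1}$, and put
$$
\mathcal D=\bar\partial-\mu\partial,\qquad S=\hat S_j\circ\Psi_j^{-1},\qquad \Xi=-(\mathcal DS)S^{-1}.
$$
Elsewhere put $\mu=0$ and $\Xi=0$. Then $\mu$ and $\Xi$ are supported in a fixed disc and tend to zero uniformly, and $\Xi$ is holomorphic in $\theta$.

Let $\mathcal C$ be the Cauchy transform and $\mathcal B=\partial\mathcal C$ the Beurling transform, which is bounded on $L^4$. For large $n$ the operator $\mathcal P=\mathcal C(1-\mu\mathcal B)^{-1}$ is a right inverse of $\mathcal D$. It maps $L^4$ functions supported in the fixed disc to continuous $W^{1,4}_{\rm loc}$ functions that vanish at infinity, and $\|\mathcal Pg\|_\infty\le C\|g\|_4$ with $C$ independent of $n$. The function $f(z)=z+\mathcal P\mu(z)$ is the principal solution of the Beltrami equation $\mathcal Df=0$, and is therefore a homeomorphism of $\C$; see \cite[Chapters~4 and~5]{AIM} for these facts. The equation
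$$
R=I+\mathcal P(R\,\Xi)
$$
is solved by a Neumann series in the bounded continuous matrix functions. The solution is holomorphic in $\theta$ and satisfies $\mathcal D(RS)=0$ inside $\Psi_j(\Delta_j)$. Both $f(z)-z$ and $R-I$ tend to zero uniformly. All these operations respect complex conjugation. Hence $f$ preserves $\R$, and also $\C_+$ because $f(z)=z+O(1/z)$.

Set $f_\infty=f$ and $R_\infty=R$ on $\Delta_\infty$, and $f_j=f\circ\Psi_j$ and $R_j=(R\circ\Psi_j)\hat S_j$ on $\Delta_j$. By the chain rule and Weyl's lemma, these functions are holomorphic in the interiors of their domains. They are continuous up to the boundary and satisfy the matching relations in (i) on $\Gamma_j$. By Morera's theorem, those relations continue them holomorphically across the boundary. The function $\det R\circ f^{-1}$ is entire and tends to $1$ at infinity, so all determinants equal $1$.

By (G2), the systems $(R_j*A_j)\circ f_j^{-1}$ agree on overlaps. They define an entire system of Schr\"odinger type, which by Liouville's theorem has the form
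$$
\begin{pmatrix}a(\theta)&1\\b(\theta)-z&-a(\theta)\end{pmatrix}.
$$
Evaluate it at $f(z_*)$. By (G3) and Cauchy estimates in $\theta$, we get $a\to0$ and $b\to W$ locally uniformly on $\T_{K''}$. The gauge $I+a\sigma_-$ transforms this system into $A_{\tilde V}$ with $\tilde V=b+a^2+\partial_\omega a$. Replacing every $R_j$ by $(I+a\sigma_-)R_j$ completes the proof.
\end{proof}

\begin{coro}\label{c.glue}
Suppose in addition that each $A_j$ has a Floquet structure, that these structures correspond to each other under $(\psi_j,S_j)$ near $\Gamma_j\cap\C_+$, and that the gauge in the structure of $A_\infty$ extends to a real gauge that is regular at infinity. Then $(\omega,\tilde V)$ is a finite-gap pair on $K'$.
\end{coro}

\begin{proof}
Transport the structures by $(f_j,R_j)$. By (i) they agree on overlaps, and the resulting structure for $A_{\tilde V}$ has the required behavior at infinity.
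\end{proof}

\section{Changing the Frequency and Opening Gaps}\label{sec:def}

We first apply the gluing procedure to systems that are conjugate to constant ones.

\begin{prop}\label{p.deform}
Let $(\omega,V)$ be a finite-gap pair on $K$ with $m$ bounded gaps. Let $K'\Subset K$ and $\omega_n\to\omega$.
\begin{itemize}
\item[{\rm (a)}] For large $n$ there are finite-gap pairs $(\omega_n,V_n)$ on $K'$ with $V_n\to V$ uniformly on $\T_{K'}$. They have $m$ bounded gaps, with the same labels $k_j$, and their band edges converge to those of $(\omega,V)$. Their maps $X,\kappa$ and $B_j,C_j$ converge to those of $(\omega,V)$, locally uniformly over $\Omega$ and $\Omega_j$, respectively.
\item[{\rm (b)}] Let $\xi_{m+1},\dots,\xi_{m'}\in\Omega\cap\R$ be distinct points with $2\kappa(\xi_j)\in\{k\cdot\omega:k\in\Z^d\}$. For large $n$ there are finite-gap pairs $(\omega_n,V_n)$ on $K'$ with $V_n\to V$ uniformly on $\T_{K'}$ and with exactly $m'$ bounded gaps. Of these, $m$ converge to the gaps of $(\omega,V)$, and one shrinks to each $\xi_j$. The bottom of the spectrum converges to $E_0$.
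\end{itemize}
\end{prop}

\begin{proof}
We treat both parts together, with $m'=m$ in (a). For $j>m$ choose $k_j$ with $2\kappa(\xi_j)=k_j\cdot\omega$, put $I_j=\{\xi_j\}$, and define $\kappa_j,B_j,C_j$ by \eqref{e.charts}. For $1\le j\le m'$ fix disjoint closed discs $\Delta_j$ that avoid $I_0$, whose real diameters are slightly larger than $I_j$, and such that $\kappa'\ne0$ on $\Gamma_j$.

For $j>m$ the matrix $X(\xi_j)$ is real and has no real eigenvector. So, if $\Delta_j$ is small, $y=(1,0)^T$ and $X(z)y$ form a basis for $z$ near $\Delta_j$. Let $Y(z)$ fix the first vector and negate the second. Then $Y$ is real and traceless, $Y^2=I$, and $YX=-XY$. Put
$$
\tilde C_j=C_j\quad(j\le m),\qquad \tilde C_j=C_j+n^{-1}Y\quad(j>m).
$$
In the second case $\det\tilde C_j=\kappa_j^2-n^{-2}$. From now on the action $*$ refers to $\omega_n$. We define
$$
A_\infty=B_0*C_0,\qquad A_j=B_j*\tilde C_j\quad(1\le j\le m').
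$$
Then (G3) holds with $W=V$.

Near $\Gamma_j$ write $\tilde C_j=w_jX_j$, where $w_j$ is the square root of $\det\tilde C_j$ close to $\kappa_j$. Thus $X_j^2=-I$ and $X_j\to X$. Since $\kappa'\neq0$ on $\Gamma_j$, the equation
$$
\kappa(\psi_j(z))=w_j(z)+\tfrac12k_j\cdot\omega_n
$$
defines a real holomorphic map $\psi_j$ that tends to the identity on a fixed neighborhood of $\Gamma_j$. The matrix $N_j=\frac12\big(I-(X\circ\psi_j)X_j\big)$ tends to $I$ and satisfies $N_jX_j=(X\circ\psi_j)N_j$. Set
$$
S_j=(B_0\circ\psi_j)\,N_j\,e_{k_j}(X_j)\,B_j^{-1}.
$$
Then (G1) follows from \eqref{e.charts}, and (G2) follows from the definition of $\psi_j$.

The system $A_\infty$ has the Floquet structure $(B_0,X,\kappa)$, with label $0$ everywhere. Its pullback under $(\psi_j,S_j)$ is
$$
\big(B_je_{-k_j}(X_j),\ X_j,\ w_j+\tfrac12k_j\cdot\omega_n\big).
$$
This triple extends over the upper half of $\Delta_j$, since $\kappa_j$ is not real there and so $\det\tilde C_j\ne0$. All real points have the label $k_j$. Corollary~\ref{c.glue} now gives finite-gap pairs $(\omega_n,V_n)$ with $V_n\to V$.

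By \eqref{e.crit}, the new spectrum is the image of $\{\det C_0\ge0\}\cap\Delta_\infty$ under $f_\infty$, together with the images of $\{\det\tilde C_j\ge0\}\cap\Delta_j$ under the $f_j$. This proves the statements about gaps and labels. In case (a), the new maps $B_j$ and $C_j$ at the point $f_j(z)$ are
$$
R_j(z,\theta)B_j(z,\theta)R_j(z,0)^{-1}\quad\text{and}\quad R_j(z,0)C_j(z)R_j(z,0)^{-1},
$$
and the new $\kappa_j$ is $\kappa_j(z)$. The same formulae with $f_\infty,R_\infty$ give the new $B_0,C_0,\kappa$ on the exterior region. The asserted convergence follows from Proposition~\ref{p.glue}(iii) and \eqref{e.charts}.
\end{proof}

\section{Slow Modulations of Finite-Gap Potentials}\label{sec:adi}

This section contains the main step of the construction. The essential point in the following statement is that $r$ does not depend on $n$.

\begin{prop}\label{p.adiabatic}
Let $(\omega,V)$ be a finite-gap pair on $K$, and let $K'\Subset K$. Suppose that $\ell\cdot\omega=0$ for some $\ell\in\Z^d\setminus\{0\}$ and that every band of $\Sigma(\omega,V)$ has length greater than $2\delta>0$. Put $\omega_n=\omega+\ell/(n|\ell|^2)$. Then there are $r>0$ and, for large $n$, finite-gap pairs $(\omega_n,W_n)$ on $K'_r=\{y\in K':|\ell\cdot y|<r\}$ such that
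$$
W_n(\theta)\to V(\theta)+\delta\cos(\ell\cdot\theta)\quad\text{uniformly on }\T_{K'_r}.
$$
\end{prop}

To begin the proof, fix $K'\Subset K''\Subset K$ and let $(\omega_n,V_n)$ be the pairs on $K''$ given by Proposition~\ref{p.deform}(a). Throughout this section, the action $*$ and the objects of Proposition~\ref{p.structure} refer to $(\omega_n,V_n)$. These objects converge as $n\to\infty$, so bounds on compact sets are uniform in $n$. We write
$$
\varepsilon=1/n,\qquad \zeta=\ell\cdot\theta,\qquad u=z-\delta\cos\zeta .
$$
On functions of $\zeta$ we have $\partial_{\omega_n}=\varepsilon\partial_\zeta$.

\subsection{The Discs and the Local Systems}

By the assumption on the bands, there are pairwise disjoint closed discs $\Delta_0,\dots,\Delta_m$ whose real diameters contain in their interiors the limits of the intervals $[E_0-\delta,E_0+\delta]$ and $[E_j^--\delta,E_j^++\delta]$, $1\le j\le m$, respectively. For a small $r_0>0$, consider the filled ellipse $\{z-\delta\cos\zeta:|\im\zeta|\le r_0\}$ centered at $z$. It lies in $\Omega_j$ when $z$ is near $\Delta_j$. It avoids $E_0,I_1,\dots,I_m$ when $z$ is outside the discs or near their boundaries. We only consider $|\im\zeta|\le r_0$.

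The pair $(X,\kappa)$ continues analytically across $(-\infty,E_0)$, at the cost of becoming defined only up to a common sign. We always choose a germ at $z$ and continue it over the ellipse. The gauges and systems below do not depend on this choice, so they are single-valued.

Define the averages
$$
\rho_j(z)=\frac1{2\pi}\int_0^{2\pi}\kappa_j(z-\delta\cos s)\,ds=\rho_0(z)-\tfrac12k_j\cdot\omega_n .
$$
Call the real points of the circles $\Gamma_j=\partial\Delta_j$, except for the left one on $\Gamma_0$, \emph{crossing points}. At a crossing point $\rho_j$ is real and $\rho_j'>0$, also in the limit $n\to\infty$. So the limit of $\rho_j$ is not constant, and after a slight change of the radii we may assume that $|\rho_j'|$ is bounded below on a fixed neighborhood of $\Gamma_j$. Now we move the crossing points by $O(\varepsilon)$, adjusting the discs accordingly, so that
\begin{equation}\label{e.midband}
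2\rho_j(E)/\varepsilon\in\Z+\tfrac12\quad\text{at every crossing point }E\in\Gamma_j .
\end{equation}

We use Kato's adiabatic transport \cite{K}. Put
$$
\Lambda=\tfrac14[X,X']=\frac{[C_0,C_0']}{4\det C_0},
$$
and let $\Pi(z,u)$ solve $\partial_u\Pi=\Lambda(u)\Pi$, $\Pi(z,z)=I$, along the segment from $z$ to $u$. Since $X^2=-I$, we have $[\Lambda,X]=X'$ and $\Lambda X=-X\Lambda$. Hence
\begin{equation}\label{e.transport}
\Pi(z,u)X(z)\Pi(z,u)^{-1}=X(u).
\end{equation}
The systems to be glued are
\begin{align*}
A_j&=B_j(u,\theta)*C_j(u),\qquad 0\le j\le m,\\
A_\infty&=P*\big(\kappa(u)X(z)\big),\qquad P(z,\theta)=B_0(u,\theta)\Pi(z,u).
\end{align*}
Here $\partial_{\omega_n}$ also acts on $u$, through $\zeta$.

By Proposition~\ref{p.structure}(c), $\Lambda(z)=O(1/z)$ and $\kappa(u)/\kappa(z)=1+O(1/z)$. Thus $P$ is regular at infinity and $\kappa(u)X(z)=(\kappa(u)/\kappa(z))C_0(z)$ is of Schr\"odinger type. For fixed $z$ we have $A_\infty(z,\theta)=A_{V_n}(u,\theta)+O(\varepsilon)$, by \eqref{e.transport}. This verifies (G3) with $W=V+\delta\cos(\ell\cdot\theta)$.

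The function $\beta(z,\zeta)=\varepsilon^{-1}\int_0^\zeta\big(\kappa(z-\delta\cos s)-\rho_0(z)\big)\,ds$ is $2\pi$-periodic in $\zeta$, and
\begin{equation}\label{e.outer}
\big(P\exp(\beta X(z)),\ X(z),\ \rho_0(z)\big)
\end{equation}
is a Floquet structure for $A_\infty$ with label $0$ everywhere. Its gauge is regular at infinity. Indeed, $\exp(\beta X)=(\cos\beta)I+\kappa^{-1}(\sin\beta)C_0$, and for fixed $n$ the function $\beta/\kappa$ is single-valued and $O(1/z)$.

\subsection{Diagonalization Near the Circles}

Near $\Gamma_j$ we have
\begin{equation}\label{e.kato}
C_j(u)=\Pi(z,u)*\big(\kappa_j(u)X(z)+\varepsilon F\big),\qquad F=-\delta\sin\zeta\;\Pi^{-1}\Lambda(u)\Pi,
\end{equation}
and $F$ anticommutes with $X(z)$.

\begin{lemma}\label{l.diag}
There is $r_1>0$ with the following property. For large $n$ there are holomorphic functions $N(z,\zeta)$ and $\lambda(z,\zeta)$, defined for $\operatorname{dist}(z,\Gamma_j)<\varepsilon^2$ and $|\im\zeta|<r_1$ and $2\pi$-periodic in $\zeta$, such that $N$ and $\lambda X(z)$ are real and
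$$
\kappa_j(u)X(z)+\varepsilon F=N*\big(\lambda X(z)\big),\qquad N=I+O(\varepsilon),\qquad \lambda=\kappa_j(u)+O(\varepsilon^2).
$$
For $z\in\Gamma_j$, the two estimates also hold after one differentiation in $z$.
\end{lemma}

\begin{proof}
Cover $\Gamma_j$ by finitely many fixed small discs. Over each of them choose a holomorphic basis, uniformly bounded with uniformly bounded inverse, in which $X(z)=\operatorname{diag}(i,-i)$. Then $F=\left(\begin{smallmatrix}0&p\\q&0\end{smallmatrix}\right)$. Write $g(z,\zeta)=\kappa_j(u)$. The functions $p,q,g$ are bounded, and $|g|\ge c_0>0$. Suppose that $a$ and $b$ are periodic solutions of
\begin{equation}\label{e.riccati}
\varepsilon a'+2iga=\varepsilon(q-pa^2),\qquad \varepsilon b'-2igb=\varepsilon(p-qb^2),
\end{equation}
where the prime denotes $\partial_\zeta$. Then the required identity holds with
$$
N=(1-ab)^{-1/2}\begin{pmatrix}1&b\\a&1\end{pmatrix},\qquad \lambda=g+\frac{\varepsilon}{2i}(pa-qb).
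$$
It therefore suffices to find solutions that are $O(\varepsilon)$ together with their $z$-derivatives on $\Gamma_j$, and to show that solutions of size $O(\varepsilon)$ are unique. Uniqueness makes $N$ and $\lambda X$ independent of the local choices, and real. We discuss $a$; the argument for $b$ is the same.

\emph{An approximate solution.} We iterate a number of times proportional to $1/\varepsilon$, as in Neishtadt's averaging theorem \cite{N}. Put $a_0=0$ and
$$
a_{s+1}=\frac{\varepsilon}{2ig}\big(q-a_s'-pa_s^2\big).
$$
Let $d_s$ be the supremum of $|a_{s+1}-a_s|$ for $|\im\zeta|\le r_0-2s\varepsilon/c_0$. Then $d_0=O(\varepsilon)$. By Cauchy's estimate and induction, $|a_s|\le2d_0$ on this strip and $d_s\le(\frac14+O(\varepsilon^2))d_{s-1}\le\frac12d_{s-1}$. Taking $s=\lfloor c_0r_0/(4\varepsilon)\rfloor$ gives a function $a_*=O(\varepsilon)$ that solves \eqref{e.riccati} up to an error $\mathcal E=O(e^{-c/\varepsilon})$. It is holomorphic for $z$ in the fixed disc and $|\im\zeta|\le r_0/2$.

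\emph{The linear equation.} For $z\in\Gamma_j$, we claim that $\mathcal L=\varepsilon\partial_\zeta+2ig$ has an inverse of norm $O(1/\varepsilon)$ on the continuous functions on $\R/2\pi\Z$. For real $\zeta$, the function $\im g$ vanishes identically if $z$ is a crossing point, and otherwise it has no zeros. Suppose that $\im g\le0$. Then
$$
(\mathcal L^{-1}y)(\zeta)=\frac1{\varepsilon(1-e^{-4\pi i\rho_j(z)/\varepsilon})}\int_{\zeta-2\pi}^{\zeta}\exp\Big(-\frac{2i}\varepsilon\int_s^\zeta g\Big)\,y(s)\,ds,
$$
and the exponential under the integral has modulus at most one. If $\im g\ge0$, we use the corresponding formula over $[\zeta,\zeta+2\pi]$. It remains to see that $2\rho_j(z)/\varepsilon$ stays away from $\Z$. Within distance $c_1\varepsilon$ of a crossing point this follows from \eqref{e.midband}, provided $c_1$ is small. On the rest of $\Gamma_j$ we have $|\im\rho_j|\ge c_2\varepsilon$. Indeed, $\rho_j'$ is positive and bounded below at the crossing points, where $\Gamma_j$ is vertical, and $|\im\rho_j|$ is bounded below away from them. This proves the claim.

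By a Neumann series, the same bound holds if the coefficient $2ig$ is changed by $O(\varepsilon^2)$. In particular, it holds for $\operatorname{dist}(z,\Gamma_j)<\varepsilon^2$. Two solutions $a,\tilde a$ of size $O(\varepsilon)$ satisfy $(\mathcal L+\varepsilon p(a+\tilde a))(a-\tilde a)=0$, so they coincide.

\emph{The exact solution.} For $a=a_*+\alpha$, the equation becomes
\begin{equation}\label{e.alpha}
(\mathcal L+2\varepsilon pa_*)\alpha=-\mathcal E-\varepsilon p\alpha^2 .
\end{equation}
For real $\zeta$, the contraction principle gives a periodic solution $\alpha=O(\varepsilon^{-1}e^{-c/\varepsilon})$, holomorphic in $z$. We continue it to complex $\zeta$ by integrating \eqref{e.alpha} along vertical lines. As long as $|\alpha|\le1$, we have $\varepsilon|\alpha'|\le C|\alpha|+|\mathcal E|$. By Gronwall's inequality, the continuation exists and is $O(e^{-c/(2\varepsilon)})$ for $|\im\zeta|<r_1=\min(r_0/2,c/(3C))$. Finally, Cauchy's estimate gives $\partial_za_*=O(\varepsilon)$ and $\partial_z\alpha=O(\varepsilon^{-2}e^{-c/(2\varepsilon)})$ on $\Gamma_j$.
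\end{proof}

\subsection{Matching and Continuation Into the Discs}

\begin{proof}[Proof of Proposition~\ref{p.adiabatic}]
We work on the body $\{y\in K'':|\ell\cdot y|<r_1\}$ and take $r=r_1/2$. Fix $j$, and let $w(z)$ be the mean of $\lambda(z,\cdot)$ over a period. Then $w=\rho_j+O(\varepsilon^2)$. Since $|\rho_j'|$ is bounded below, the equation
$$
\rho_j(\psi_j(z))=w(z)
$$
defines a real holomorphic map $\psi_j(z)=z+O(\varepsilon^2)$ near $\Gamma_j$. By this choice, the function
$$
\varphi(z,\zeta)=\frac1\varepsilon\int_0^\zeta\Big(\lambda(z,s)-\kappa_j\big(\psi_j(z)-\delta\cos s\big)\Big)\,ds
$$
is periodic in $\zeta$. Its integrand is $O(\varepsilon^2)$, so $\varphi=O(\varepsilon)$. On $\Gamma_j$ these estimates may be differentiated once in $z$.

Put $Q=\Pi(z,u)N\exp(\varphi X(z))$. By \eqref{e.kato} and Lemma~\ref{l.diag},
\begin{equation}\label{e.Q}
C_j(u)=Q*\Big(\kappa_j\big(\psi_j(z)-\delta\cos\zeta\big)X(z)\Big).
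\end{equation}
Define
$$
S_j=P(\psi_j(z),\theta)\;\Pi(z,\psi_j(z))\;e_{k_j}(X(z))\;Q^{-1}\,B_j(u,\theta)^{-1}.
$$
Let the factors act on $A_j$, starting from the right. The first two produce the system in parentheses in \eqref{e.Q}. The third replaces $\kappa_j$ by $\kappa$, the fourth replaces $X(z)$ by $X(\psi_j(z))$, and the last produces $A_\infty\circ\psi_j$. This is (G2).

If we replace $\psi_j$ by the identity, $N$ by $I$, and $\varphi$ by $0$, then by \eqref{e.transport} and \eqref{e.charts} the gauge $S_j$ becomes
$$
B_0(u,\theta)\,e_{k_j}(X(u))\,B_j(u,\theta)^{-1}=I.
$$
Therefore $S_j-I$ and $\partial_zS_j$ are $O(\varepsilon)$ on $\Gamma_j$, locally uniformly in $\theta$. This is (G1). Proposition~\ref{p.glue} now gives real potentials $W_n$ with the asserted limit. By Corollary~\ref{c.glue}, it remains to extend the pullback of \eqref{e.outer} to a Floquet structure for $A_j$ over a slightly enlarged disc $\Delta_j$.

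Let $\Phi(z,\zeta)$ solve $\varepsilon\partial_\zeta\Phi=C_j(u)\Phi$ with $\Phi(z,0)=I$, and let $M(z)=\Phi(z,2\pi)$. Both are real and holomorphic over a neighborhood of $\Delta_j$. Near $\Gamma_j\cap\C_+$, the periodic gauge $\tilde Q=Q\exp\big(\beta(\psi_j(z),\zeta)X(z)\big)$ satisfies $C_j(u)=\tilde Q*(wX(z))$. With $\tilde X=\tilde Q(z,0)X(z)\tilde Q(z,0)^{-1}$, this means that
$$
\tilde Q(z,\zeta)\tilde Q(z,0)^{-1}=\Phi(z,\zeta)\exp(-\zeta w\tilde X/\varepsilon),\qquad M=\exp(2\pi w\tilde X/\varepsilon).
$$
The pullback of \eqref{e.outer} is $\big(B_j(u,\theta)\tilde Qe_{-k_j}(X(z)),\,X(z),\,w+\frac12k_j\cdot\omega_n\big)$. In normalized form it reads
\begin{equation}\label{e.inner}
\Big(B_j(u,\theta)\,\Phi\exp(-\zeta w\tilde X/\varepsilon)\,e_{-k_j}(\tilde X),\ \ \tilde X,\ \ w+\tfrac12k_j\cdot\omega_n\Big).
\end{equation}

For nonreal $z$, the matrix $M(z)$ has no eigenvalue $\pm1$. Otherwise $A_j(z,\cdot)$ would have a nonzero bounded solution. By Proposition~\ref{p.glue}(ii), so would the Schr\"odinger equation with the real potential $W_n$ at the nonreal energy $f_j(z)$, which is impossible. Thus $M$ has simple eigenvalues on the upper half-disc. As this set is simply connected, $w$ and $\tilde X$ continue holomorphically to it, and so does \eqref{e.inner}.

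Finally, let $E$ be a real point of the disc. Choose the sign so that $\pm M(E)$ has nonnegative trace. Its eigenvalues then avoid $(-\infty,0]$, so $L(z)=\frac1{2\pi}\log(\pm M(z))$, with the principal logarithm, is real, holomorphic, and traceless near $E$. Hence $\Phi\exp(-\zeta L)$ is a real gauge near $E$. For $\im z>0$, the matrix $L$ is a multiple of $\tilde X$, and $e^{2\pi L}=\pm M$ gives $L=(w/\varepsilon-\nu/2)\tilde X$ for some $\nu\in\Z$. The product of the gauge in \eqref{e.inner} with $e_{k_j+\nu\ell}(\tilde X)$ is therefore $B_j(u,\theta)\Phi\exp(-\zeta L)$. So $k_j+\nu\ell$ is a label of $E$, and the proof is complete.
\end{proof}

\section{Thin Bands and Cantor Spectrum}\label{sec:thin}

In this section we show that the potentials $W_n$ have very thin spectrum near the gaps of $V$, and then we iterate. The first lemma is a version of an estimate from \cite{A} and \cite[Section~2]{DFL}.

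\begin{lemma}\label{l.periodic}
Let $v$ be a continuous real $T$-periodic function with $T\ge1$ and $|v|\le M$. Let $J\subset[-M,M]$ be an interval such that, for each $E\in J$, some transfer matrix of $-y''+vy=Ey$ has norm at least $t$. Then the part of the spectrum in $J$ is covered by at most $CT$ intervals of length at most $C/t$, where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $E\in J$ have discriminant in $(-2,2)$, and let $y$ be a Bloch solution with $\im(\bar yy')=1$. The derivative of the integrated density of states at $E$ is $(2\pi T)^{-1}\int_0^T|y|^2$; see \cite[Section~2.1]{DFL}. The fundamental matrix formed from the real and imaginary parts of $y$ has determinant one. Its squared norm at $x$ is at most
$$
|y(x)|^2+|y'(x)|^2\le C\int_x^{x+1}|y|^2\le C\int_0^T|y|^2 .
$$
Hence $t\le C\int_0^T|y|^2$, and the derivative is at least $ct/T$. Each Floquet band carries mass $1/T$, so it meets $J$ in an interval of length at most $C/t$. By comparison with $v=0$, at most $CT$ Floquet bands meet $J$.
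\end{proof}

\begin{lemma}\label{l.window}
In Proposition~\ref{p.adiabatic}, suppose that $\omega\in\Q^d$, and let $\xi$ lie in a bounded open gap of $\Sigma(\omega,V)$. Then $\Sigma(\omega_n,W_n)\cap[\xi-\delta,\xi+\delta]$ is covered by $O(n)$ intervals of length $O(e^{-cn})$, for some $c>0$.
\end{lemma}

\begin{proof}
The spectrum is independent of $\theta$, so we consider $v(x)=W_n(x\omega_n)$. This function has period $T_0n$ for a fixed $T_0$. Given $E\in[\xi-\delta,\xi+\delta]$, choose $\zeta_0\in\R$ with $E-\delta\cos\zeta_0=\xi$. For $|x-n\zeta_0|\le sn$ we have
$$
v(x)-E=V(x\omega_n)-\xi+O(s)+o(1).
$$
Let $B_j,C_j$ belong to $(\omega,V)$ and to the gap containing $\xi$. On this range of $x$, the substitution $Y=B_j(\xi,x\omega_n)Z$ gives $Z'=(C_j(\xi)+O(s)+o(1))Z$, uniformly in $E$. The matrix $C_j(\xi)$ has nonzero real eigenvalues. For a small fixed $s$ and large $n$, a cone around its expanding direction is therefore invariant and expanded at a uniform exponential rate. This produces a transfer matrix of norm at least $e^{cn}$, and Lemma~\ref{l.periodic} applies.
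\end{proof}

Fix $h>0$ and a function $\gamma:[0,\infty)\to[0,\infty)$ with $\gamma(t)=o(t)$ as $t\to\infty$. For $F=\sum_k\hat F(k)e^{ik\cdot\theta}$ holomorphic on $\T_K$, put
$$
\|F\|_K=\sup_{\T_K}|F|+\sum_{k\in\Z^d}|\hat F(k)|e^{\gamma(|k|)} .
$$
For each body $K$ there is $c>0$ with $|\hat F(k)|\le e^{-c|k|}\sup_{\T_K}|F|$. Hence uniform convergence on $\T_K$ implies convergence in this norm, however thin $K$ may be.

\begin{prop}\label{p.step}
Let $d\ge3$, let $(\omega,V)$ be a finite-gap pair on $K$ with $h\omega\in K$, and let $\tau>0$ and $\nu\ge1$. There is a finite-gap pair $(\omega',V')$ on a body $K'\subset K$ such that
$$
\omega'\in\Q^d,\qquad h\omega'\in K',\qquad |\omega'-\omega|<\tau,\qquad \|V'-V\|_{K'}<\tau,
$$
and such that $\Sigma(\omega',V')\cap(-\infty,\nu]$ is covered by finitely many open intervals $J_i$ with $\sum_i|J_i|^{1/\nu}<1/\nu$.
\end{prop}

\begin{proof}
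Whenever we shrink the body, we keep $h$ times the current frequency inside it.

The rational hyperplanes have dense union. Each has dimension $d-1\ge2$, so almost none of its vectors are multiples of rational vectors. After an arbitrarily small change of the pair, made with Proposition~\ref{p.deform}(a), we may therefore assume that $\ell\cdot\omega=0$ for some $\ell\in\Z^d\setminus\{0\}$ and that $\{k\cdot\omega:k\in\Z^d\}$ is dense in $\R$. The points at which Proposition~\ref{p.deform}(b) can open a gap are then dense in $\Sigma=\Sigma(\omega,V)$.

Fix $M\ge\nu+2$ to the right of all gaps. The set $\Sigma_M=\Sigma\cap(-\infty,M]$ consists of $m+1$ intervals. Choose $\delta\in(0,1)$ so small that their lengths exceed $10\delta$ and
$$
\|\delta\cos(\ell\cdot\theta)\|_K<\tau/2,\qquad 2(m+1)(6\delta)^{1/\nu}<1/(3\nu).
$$
Let $0<\eta<\delta$. In each of these intervals $[p,q]$, choose successively points $\xi_1<\dots<\xi_s$ at which a gap can be opened, such that
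$$
2\delta<\xi_1-p<3\delta,\qquad 2\delta<\xi_{i+1}-\xi_i<2\delta+\eta,\qquad 2\delta<q-\xi_s<5\delta .
$$
The part of $[p-\delta,q+\delta]$ outside the intervals $(\xi_i-\delta,\xi_i+\delta)$ is covered by two open intervals of length $6\delta$ and $s-1$ open intervals of length $2\eta$. Let $O$ be the union of all these small intervals, over all $[p,q]$. Their number is bounded independently of $\eta$. So for small $\eta$ the sum of the $1/\nu$-th powers of their lengths is less than $2/(3\nu)$. With $\xi$ ranging over all the chosen points, we have
\begin{equation}\label{e.cover}
\Sigma_M+[-\delta,\delta]\subset O\cup\bigcup_\xi(\xi-\delta,\xi+\delta).
\end{equation}

Apply Proposition~\ref{p.deform}(b) to these points, along a sequence in $\Q^d\cap\ell^\perp$. We obtain a finite-gap pair $(\tilde\omega,\tilde V)$, as close to $(\omega,V)$ as we wish, with $\tilde\omega\in\Q^d\cap\ell^\perp$ and with all bands longer than $2\delta$. Choose a point $\tilde\xi$ in the new gap near each $\xi$. Since \eqref{e.cover} is an open cover of a compact set, we may assume that
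$$
\big(\Sigma(\tilde\omega,\tilde V)+[-\delta,\delta]\big)\cap(-\infty,\nu+1]\subset\tilde O:=O\cup\bigcup_\xi(\tilde\xi-\delta,\tilde\xi+\delta).
$$

Now apply Proposition~\ref{p.adiabatic} to $(\tilde\omega,\tilde V)$. On $\T^d$ we have $|W_n-\tilde V|\le\delta+o(1)$. Together with Lemma~\ref{l.stable}, applied to the perturbation $(\omega_n,\tilde V)$ of $(\tilde\omega,\tilde V)$, this gives $\Sigma(\omega_n,W_n)\cap(-\infty,\nu]\subset\tilde O$ for large $n$. By Lemma~\ref{l.window}, the part outside $O$ is covered by open intervals that contribute $O(ne^{-cn/\nu})$ to the sum. Finally, $\ell\cdot h\omega_n=h/n\to0$, so $h\omega_n$ eventually lies in the body provided by Proposition~\ref{p.adiabatic}. We take $(\omega',V')=(\omega_n,W_n)$ with $n$ large.
\end{proof}

We can now prove the main result. As in \cite{DFG}, a \emph{Cantor set} is a closed, nowhere dense subset of $\R$ without isolated points; it need not be bounded.

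\begin{theorem}\label{t.main}
Let $d\ge3$, let $h,\eta>0$, and let $\gamma:[0,\infty)\to[0,\infty)$ satisfy $\gamma(t)=o(t)$. There is a dense $G_\delta$ set of rationally independent vectors $\omega\in\R^d$, for each of which there is a function $V:\T^d\to\R$ with the following properties.
\begin{itemize}
\item[{\rm (i)}] $\sum_{k\in\Z^d}|\hat V(k)|e^{\gamma(|k|)}<\eta$.
\item[{\rm (ii)}] For every $\theta\in\T^d$, the potential $x\mapsto V(\theta+x\omega)$ extends holomorphically to the strip $|\im x|<h$, where it is bounded by $\eta$.
\item[{\rm (iii)}] The spectrum $\Sigma$ of $H_{\omega,V,\theta}$, which is independent of $\theta$, is a Cantor set of Hausdorff dimension zero. In particular, it has zero Lebesgue measure.
\item[{\rm (iv)}] For every $\theta\in\T^d$, the spectrum of $H_{\omega,V,\theta}$ is purely singular continuous. The Lyapunov exponent vanishes on $\Sigma$.
\end{itemize}
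\end{theorem}

\begin{proof}
We use the Banach-Mazur game, in which two players alternately choose nonempty open sets $O_1\supset O_1'\supset O_2\supset\cdots$ in $\R^d$. A set contains a dense $G_\delta$ if the second player can force $\bigcap_\nu O_\nu$ to lie in it \cite[Theorem~8.33]{Ke}. We describe a strategy for the second player.

At the start of round $\nu$ we hold a number $\tau_\nu>0$ and a finite-gap pair $(\tilde\omega_\nu,\tilde V_\nu)$ on a body $\tilde K_\nu$, with $\tilde\omega_\nu\in O_\nu$ and $h\tilde\omega_\nu\in\tilde K_\nu$. In the first round we take $\tau_1=\eta/4$, any $\tilde\omega_1\in O_1$, $\tilde V_1=0$, and a large ball $\tilde K_1$. Proposition~\ref{p.step} gives a finite-gap pair $(\omega_\nu,V_\nu)$ on $K_\nu\subset\tilde K_\nu$ with
$$
\omega_\nu\in O_\nu\cap\Q^d,\qquad h\omega_\nu\in K_\nu,\qquad \|V_\nu-\tilde V_\nu\|_{K_\nu}<\tau_\nu,
$$
together with covering intervals $J_i$. Let $T_\nu\ge\nu$ satisfy $T_\nu\omega_\nu\in2\pi\Z^d$.

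Choose $\tau_{\nu+1}\le\tau_\nu/2$ so small that the following statements hold for all $\theta$, whenever $|\omega-\omega_\nu|\le\tau_{\nu+1}$ and $\|V-V_\nu\|_\infty\le4\tau_{\nu+1}$:
\begin{itemize}
\item[(A)] The set $\sigma(H_{\omega,V,\theta})\cap(-\infty,\nu]$ is covered by the $J_i$, and the Lyapunov exponent is at most $1/\nu$ on it.
\item[(B)] $|V(\theta+x\omega)-V_\nu(\theta+x\omega_\nu)|\le\nu^{-T_\nu}$ for $|x|\le2T_\nu$.
\end{itemize}
This is possible by Lemma~\ref{l.stable} and the uniform continuity of $V_\nu$.

Next choose $\tilde K_{\nu+1}\Subset K_\nu$ containing $h\omega_\nu$. We play a ball $O_\nu'$ centered at $\omega_\nu$, of radius at most $\tau_{\nu+1}$, whose closure lies in $O_\nu\cap h^{-1}\tilde K_{\nu+1}$. By Proposition~\ref{p.deform}(a), which applies to every sequence tending to $\omega_\nu$, we can take it so small that each of its points is the frequency of a finite-gap pair on $\tilde K_{\nu+1}$ whose potential is within $\tau_{\nu+1}$ of $V_\nu$ in $\|\cdot\|_{\tilde K_{\nu+1}}$. Whatever set $O_{\nu+1}$ is played next, we thus have a pair with which to start round $\nu+1$.

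The intersection of the sets $O_\nu$ is a single point $\omega$, and $h\omega\in K_\nu$ for every $\nu$. Moreover, $\|V_1\|_{K_1}<\tau_1$ and $\|V_{\nu+1}-V_\nu\|_{K_{\nu+1}}<2\tau_{\nu+1}$. Hence $V_\nu$ converges to a function $V$ that satisfies (i). It also satisfies (ii), since $\theta+x\omega\in\T_{K_\nu}$ for $|\im x|<h$ and all $\nu$. The pair $(\omega,V)$ obeys (A) and (B) for every $\nu$.

Let $\alpha>0$. For $\nu\ge1/\alpha$, the cover in (A) satisfies $\sum_i|J_i|^\alpha<1/\nu$. So the spectrum has zero $\alpha$-dimensional Hausdorff measure, and hence dimension zero. In particular, it is nowhere dense and there is no absolutely continuous spectrum. By (A), the Lyapunov exponent vanishes on it. Gordon's theorem \cite{G} states that a bounded potential which is approximated as in (B) by potentials of periods $T_\nu\to\infty$ produces no eigenvalues. The spectrum is therefore purely singular continuous and has no isolated points.

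It remains to intersect the resulting set of frequencies with the dense $G_\delta$ set of rationally independent vectors. For these the flow on $\T^d$ is minimal, so the spectrum does not depend on $\theta$.
\end{proof}

With $\gamma(t)=t/\log(e+t)$, the function $V$ belongs to $C^\infty(\T^d)$ and to every Gevrey class of order greater than one. This gives the smooth quasi-periodic potentials with zero-measure spectrum whose existence was doubted in \cite{DFG}. By (iii) and the mass distribution principle, the integrated density of states is not H\"older continuous on any open interval that meets $\Sigma$.

Each $V_\nu$ is real-analytic on the torus. However, Proposition~\ref{p.adiabatic} confines it to a region $|\ell\cdot\im\theta|<r$, and the vectors $\ell$ grow without bound during the construction. The method therefore leaves the following question open.

\begin{quest}
Does $H_{\omega,V,\theta}$ have spectrum of positive Lebesgue measure for every real-analytic $V:\T^d\to\R$ and every $\omega\in\R^d$?
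\end{quest}

\end{document}
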